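\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\title[Unstable motivic homotopy groups of spheres over finite fields]{Unstable motivic homotopy groups of spheres over finite fields at the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BSL}{\mathrm{BSL}}
\newcommand{\BSU}{\mathrm{BSU}}
\newcommand{\upi}{\underline{\pi}}
\newcommand{\KM}{\mathbf{K}^{M}}
\newcommand{\sfW}{\mathsf{W}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
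\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\colim}{colim}

\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $k$ be a finite field of characteristic $p$. We show that the $p$-local unstable motivic homotopy groups of the spheres $(\bbP^1)^{\wedge n}$ and $\bbA^n\setminus 0$ over $k$ are the $E_2$ terms of the unstable Adams--Novikov spectral sequences of $S^{2n}$ and $S^{2n-1}$. Moreover, the finite $p$-local complexes with cells $(\bbP^1)^{\wedge w}$, $w\geq 2$, form an ordinary category, which is equivalent to a category of unstable $\MU$-coalgebras. For odd $p$ we also find the homotopy sheaves of these spaces with $\bbZ/p^r$ coefficients. The main step is a proof of Hopkins's Wilson space hypothesis at the characteristic.
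\end{abstract}

\maketitle

\section{Introduction}

Bendersky, Curtis and Miller \cite{BCM} approximated the homotopy groups of a simply connected space $Y$ by means of complex cobordism. Their unstable Adams--Novikov spectral sequence at a prime $p$ has the form
\begin{equation*}
E_2^{f,t}(Y)\Longrightarrow \pi_{t-f}(Y)_{(p)}.
\end{equation*}
When $Y$ has free homology, the $E_2$ term is an Ext group in a category of unstable coalgebras, and it can be calculated from an explicit cobar complex. The differentials have no such description, and they are far from understood even for $Y=S^3$.

Over a field $k$ there is a bigraded family of motivic spheres, which includes $S^{2n,n}=(\bbP^1)^{\wedge n}$ and $S^{2n-1,n}=\bbA^n\setminus 0$. A pointed motivic space $X$ thus has bigraded homotopy groups $\pi_{s,w}X=[S^{s,w},X]$. The stable groups of spheres over finite fields were studied by Wilson and {\O}stv{\ae}r \cite{WO}, who compared them with the classical stems away from the characteristic. Bachmann, Burklund and Xu \cite{BBX} then treated almost all fields, again away from the characteristic. Very recently Bachmann and Hopkins \cite{BH} determined the motivic Steenrod algebra at the characteristic. They deduced that the $p$-complete stable stems of a perfect field of characteristic $p$ form the $E_2$ term of the stable Adams--Novikov spectral sequence.

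Much less is known unstably, although it is the unstable homotopy of $\bbA^n\setminus 0$ that governs the splitting of vector bundles. Morel \cite{Morel} found the first nonzero homotopy sheaf. The next ones were studied by Asok and Fasel \cite{AF} and by Asok, Wickelgren and Williams \cite{AWW}. The suspension theorem of Asok, Bachmann and Hopkins \cite{ABH} reduces a range of degrees to stable calculations. In this paper we calculate the $p$-primary part in all degrees over finite fields of characteristic $p$.

\begin{theorem}\label{thm:spheres}
Let $k$ be a finite field of characteristic $p$. For $n\geq 2$ and $s\geq w\geq 0$ there are isomorphisms
\begin{align*}
\pi_{s,w}(S^{2n,n})_{(p)}&\cong E_2^{2w-s,\,2w}(S^{2n}),\\
\pi_{s,w}(\bbA^n\setminus 0)_{(p)}&\cong E_2^{2w-s-1,\,2w-1}(S^{2n-1}).
\end{align*}
\end{theorem}
\begin{proof}
See propositions \ref{prop:even} and \ref{prop:odd}.
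\end{proof}

So every class in the topological $E_2$ term is represented by a map of motivic spheres, whether or not it survives in topology. The groups do not depend on $k$, and the same formulas hold over $\overline{\bbF}_p$. Proposition \ref{prop:even} also gives an algebraic formula for every sphere $S^{a,b}$ with $a>2b\geq 4$.

Bachmann and Hopkins remark that $p$-local motivic homotopy theory in characteristic $p$ resembles rational homotopy theory \cite[Remark 1.7]{BH}. Our second theorem is a precise result of this kind. An \emph{unstable coalgebra} is a graded rational coalgebra $C$, together with a lattice in $\MU_*\otimes \overline C$ that is closed under unstable operations; see definition \ref{def:coalgebra}.

\begin{theorem}\label{thm:equivalence}
Consider the $p$-local motivic spaces over $k$ that are obtained from a point by attaching finitely many cells along maps from spheres $S^{2w-1,w}$ with $w\geq 2$. The functor
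\begin{equation*}
X\longmapsto \bigl(H_{2*,*}(X;\bbQ),\ \widetilde{\MGL}_{2*,*}(X)\bigr)
\end{equation*}
is an equivalence from the $\infty$-category of these spaces to the ordinary category of finite-dimensional unstable coalgebras. In particular, all pointed mapping spaces between them are discrete.
\end{theorem}
\begin{proof}
The functor is fully faithful by theorem \ref{thm:maps} and essentially surjective by proposition \ref{prop:realization}.
\end{proof}

At every prime there are topological vector bundles on projective spaces that are invisible to Chern classes. The rank two bundles of Rees are examples, and motivic versions of them are constructed in \cite{AFH1}. This does not happen at the characteristic, in any rank.

\begin{corollary}\label{cor:bundles}
Let $Y$ be a connected smooth projective variety over $k$ with a decomposition into affine spaces, or an affine bundle over such a variety. For all $r\geq 2$ the map
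\begin{equation*}
[Y,(\BSL_r)_{(p)}]\to [Y,\BSL_{(p)}]=SK_0(Y)_{(p)}
\end{equation*}
is injective. Its image consists of the classes whose Chern classes $c_i$ vanish for $i>r$.
\end{corollary}

At odd primes we can pass from finite fields to all fields of characteristic $p$. Write $\upi_i$ for $\bbA^1$-homotopy sheaves and $\KM_w$ for the unramified Milnor $K$-theory sheaf. Write $E_2(Y;\bbZ/p^r)$ for the cohomology of the cobar complex reduced mod $p^r$.

\begin{theorem}\label{thm:sheaves}
If $p$ is odd, $n\geq 2$, $i\geq 3$ and $r\geq 1$, there is an isomorphism of sheaves on smooth $\bbF_p$-schemes
\begin{equation*}
\upi_i(\bbA^n\setminus 0;\bbZ/p^r)\cong\bigoplus_{w} E_2^{w-i-1,\,2w-1}(S^{2n-1};\bbZ/p^r)\otimes \KM_w.
\end{equation*}
\end{theorem}
\begin{proof}
Combine propositions \ref{prop:odd} and \ref{prop:sheaves}.
\end{proof}

The proofs resolve a space by infinite loop spaces of algebraic cobordism, following a program of Asok, Fasel and Hopkins (see \cite{AFH1}). In topology these spaces have free even homology, by a theorem of W.~S.~Wilson \cite{Wilson}. The motivic analogue is Hopkins's \emph{Wilson space hypothesis}. We prove it at the characteristic.

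\begin{theorem}\label{thm:wilson-intro}
For $n\geq 2$, the $\bbZ_{(p)}$-motive of $\Omega^\infty\Sigma^{2n,n}\MGL$ over $k$ is a sum of Tate motives $\bbZ_{(p)}(w)[2w]$. Its $p$-local $\MGL$-homology is isomorphic to the $p$-local $\MU$-homology of $\Omega^\infty\Sigma^{2n}\MU$.
\end{theorem}
\begin{proof}
See theorem \ref{thm:wilson} and proposition \ref{prop:lattice}.
\end{proof}

Wilson spaces in characteristic zero are the subject of separate work of Bachmann and Hopkins, which is referred to in \cite[\S1]{BH} and is not used here. Our proof compares two bounds. The slice tower builds the space from Eilenberg--Mac Lane spaces, so its homology lies in bidegrees $(a,b)$ with $a\geq 2b$. On the other hand, by \cite{EHKSY,BEHKSY} its motive is a retract of a colimit of motives of smooth moduli spaces. This forces $a\leq 2b$.

\begin{remark}
We depend on \cite{BH} for the two stable and Eilenberg--Mac Lane space statements collected in theorem \ref{thm:BH}. We make no claim about primes other than $p$, or about the spheres $S^{a,b}$ with $a<2b-1$. At $p=2$ we calculate homotopy groups over finite fields, but not homotopy sheaves.
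\end{remark}

\section{Tate spectra and Tate spaces}

\subsection{Conventions}

Let $k$ be a finite field of characteristic $p$ with $q$ elements, and put $R=\bbZ_{(p)}$. A space is a pointed motivic space over $k$, and $\Map$ is the space of pointed maps. Connectivity refers to homotopy sheaves. We use the following results of Morel \cite{Morel}, which hold over finite fields by \cite{HK}.
\begin{itemize}
\item Motivic localization preserves connectivity, and it preserves fiber sequences with simply connected base (see also \cite[\S2.3]{AWW}).
\item The homotopy sheaves of simply connected spaces and of $S^1$-spectra are strictly $\bbA^1$-invariant.
\item We have $\pi_{i+w,w}X=(\upi_iX)_{-w}(k)$, and $A\mapsto A_{-w}(k)$ is exact on strictly $\bbA^1$-invariant sheaves.
\end{itemize}
From now on all spectra and all simply connected spaces are localized at $p$. This tensors their homotopy sheaves with $R$ \cite{AFH2}.

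We write $\Sigma^\infty$ for $S^1$-stabilization, and $\sigma^\infty\dashv\omega^\infty$ for the adjunction between $S^1$-spectra and $\bbP^1$-spectra. An object of either category is \emph{$n$-effective} if it lies in the localizing subcategory generated by the $\bbG_m^{\wedge n}\wedge U_+$ with $U$ smooth. The $n$-effective cover is $f_n$, and the slices are $s_n$.

Let $H$ be the motivic cohomology spectrum with coefficients in $R$. The motive of an $S^1$-spectrum $F$ is the $H$-module $M(F)=H\wedge\sigma^\infty F$. For a space $X$ we put $M(X)=M(\Sigma^\infty X)$. For an $H$-module $N$, let
\begin{equation*}
N_w=\map_H(\Sigma^{2w,w}H,N)\in D(R)
\end{equation*}
be its part of \emph{weight} $w$. The homological degree in $N_w$ is the \emph{Chow degree}. We call $N$ \emph{Tate} if it lies in the localizing subcategory generated by the $\Sigma^{2w,w}H$. The motivic cohomology of $k$ in positive weights is torsion prime to $p$, so $\pi_{**}H=R$. Hence $N$ is Tate if and only if the map $\bigoplus_w N_w\otimes\Sigma^{2w,w}H\to N$ is an equivalence.

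A Tate module $N$ is \emph{Chow connective} if every $N_w$ is connective. It is \emph{pure} if every $N_w$ is free and concentrated in degree zero. It has \emph{finite type} if $N_w=0$ for $w<0$ and every $N_w$ is bounded below with finitely generated homotopy groups. For a space $X$, put $h(X)=\bigoplus_w\pi_0M(X)_w$.

Finally, $L$ is the $p$-local Lazard ring, graded by weight.

\subsection{Results from the literature}

Put $K_n=\Omega^\infty\Sigma^{2n,n}H$. Let $x_1,\dots,x_n$ be the first Chern classes on $(\bbP^\infty)^n$, in motivic cohomology or in cobordism.

\begin{theorem}[Bachmann--Hopkins]\label{thm:BH}\
\begin{enumerate}[(a)]
\item The map $\MGL/(a_1,a_2,\dots)\to H$ is an equivalence. Hence $s_j\MGL=L_j\otimes\Sigma^{2j,j}H$, the spectrum $f_j\MGL$ is $j$-connective, and $\pi_{**}\MGL=L$ is concentrated in the bidegrees $(2j,j)$.
\item For $n\geq 1$ the motive $M(K_n)$ is Tate, Chow connective and of finite type. It has weights $\geq n$, and $M(K_n)_n=R$. The ring $h(K_{n+})$ is generated by the image of the map $x_1\cdots x_n\colon(\bbP^\infty)^n\to K_n$. Rationally, $M(K_{n+})$ is the symmetric algebra on $\Sigma^{2n,n}H\bbQ$.
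\end{enumerate}
\end{theorem}
\begin{proof}
The first claim of (a) is \cite[Theorem 1.3]{BH}, and the consequences are derived as in \cite[\S8]{Hoyois}.

We explain how to read off (b) from \cite{BH}. By \cite[Theorem 1.6]{BH}, the space $K_n$ is the $n$th extended power $D_n^\otimes K_1$ in normed monoids. The free normed monoid functor $T$ satisfies $D_n^\otimes TY\simeq TD_nY$, and $M((TY)_+)$ is the free normed algebra on $M(Y)$. On cellular $H\bbF_p$-modules, free normed algebras are derived symmetric algebras for the Chow $t$-structure; see the proof of \cite[Corollary 1.11]{BH}. The same is true rationally. So the extended powers of a pure Tate $H$-module are its ordinary symmetric powers.

Now resolve $K_1$ by the normed monoids $T^{\bullet+1}K_1$, and recall that $M(K_1)=M(\bbP^\infty)$ is pure. Since $D_n^\otimes$ preserves sifted colimits, $M(K_{n+})$ is the geometric realization of the pure modules of finite type
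\begin{equation*}
\Sym\bigl(\Sym^n M(T^\bullet K_1)\bigr).
\end{equation*}
Their weight $n$ part is constant with value $R$, and the term of simplicial degree zero is $\Sym(\Sym^nM(\bbP^\infty))$. This gives the integral claims. The rational claim follows from the same formula, because $TS^{2,1}\to K_1$ is an equivalence on rational motives.
\end{proof}

The next theorem holds over every perfect field. Part (a) is in \cite[\S6]{BY}. Part (b) is due to Levine \cite[\S7]{Levine}; see also \cite{BE}. Part (c) comes from the comparison of effective hearts in \cite{BY,Bac23}, in the form used in \cite[\S\S2.2 and 4.1]{ABH}.

\begin{theorem}\label{thm:effective}\
\begin{enumerate}[(a)]
\item The functor $f_n$ on $S^1$-spectra preserves connectivity.
\item The functor $\omega^\infty$ preserves $n$-effective objects. The functor $\Omega_{\bbG_m}$ takes $(n+1)$-effective $S^1$-spectra to $n$-effective ones.
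\item Let $F$ be a $2$-effective and $i$-connective $S^1$-spectrum. Then $\upi_iF\cong\omega^\infty B$ for some $B$ in the heart of the homotopy $t$-structure on $\bbP^1$-spectra.
\end{enumerate}
\end{theorem}

\subsection{Tate spaces}

\begin{definition}
Let $\calE$ be the class of bounded below $2$-effective $S^1$-spectra $F$ for which $M(F)$ is Tate. A \emph{Tate space} is a simply connected space $X$ with $\Sigma^\infty X\in\calE$. It has \emph{finite type} if $M(X)$ does.
\end{definition}

The class $\calE$ is closed under finite limits, smash products and uniformly bounded below colimits.

\begin{lemma}\label{lem:approx}
Suppose that for every $c$ an $S^1$-spectrum $F$ admits a map with $c$-connective fiber to an object of $\calE$. Then $F\in\calE$.
\end{lemma}
\begin{proof}
Consider the exact functors that send $F$ to $F/f_2F$ and to the cofiber of $\bigoplus_wM(F)_w\otimes\Sigma^{2w,w}H\to M(F)$. Both preserve connectivity and vanish on $\calE$. So their values on $F$ are $c$-connective for all $c$, and hence zero.
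\end{proof}

For an $H$-module $N$, let $\Phi(N)$ be the fiber of the counit $M(\omega^\infty N)\to N$.

\begin{lemma}\label{lem:EM-spaces}
Let $n\geq 2$.
\begin{enumerate}[(a)]
\item The deloopings $B^mK_n$ are Tate spaces of finite type, and $M(B^mK_n)$ lies in Chow degrees $\geq m$.
\item If $N$ is a bounded below Tate module with weights $\geq n$, then $\omega^\infty N\in\calE$. The module $\Phi(N)$ is rationally trivial and has weights $>n$.
\item If $p$ is odd, $\Phi(\Sigma^{2n,n}H)$ is $(n+2)$-connective.
\end{enumerate}
\end{lemma}
\begin{proof}
For a connected $S^1$-spectrum $E$, the spectrum $\Sigma^\infty\Omega^\infty E$ is approximated to arbitrary connectivity by a tower with layers $(E^{\wedge j})_{h\Sigma_j}$. By theorem \ref{thm:effective}(a,b), it follows that $\Sigma^\infty B^mK_n$ is $2$-effective. The rest of (a) follows from theorem \ref{thm:BH}(b) by the bar construction.

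We have
\begin{equation*}
\omega^\infty\Sigma^{2n,n}H=\colim_m\Sigma^{-m}\Sigma^\infty B^mK_n.
\end{equation*}
The motive of this colimit is Chow connective with weights $\geq n$. Its weight $n$ part is $R$, and rationally it is $\Sigma^{2n,n}H\bbQ$. This proves (b), since $\omega^\infty$ preserves colimits.

A cell of weight $w$ and Chow degree $c$ is $(w+c)$-connective. So for (c) we only need to rule out Chow degree zero in weight $n+1$. In Chow degree zero, the motive of the colimit is the module of indecomposables of $h(K_{n+})$. Let $b_i$ generate $H_{2i,i}(\bbP^\infty)$. In weight $n+1$ the indecomposables are generated by the images of $b_2\otimes b_1^{\otimes(n-1)}$ and its permutations. Inverting the line bundle on the factor carrying $b_2$ fixes such a class. It also covers the inversion of $K_n$, which acts by $-1$ on indecomposables. Hence these images vanish when $p$ is odd.
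\end{proof}

For a Tate space $X$ of finite type, let $\calO(X)$ be the weightwise dual of $M(X_+)$. It is a commutative algebra in Tate modules. It lies in weights $\leq 0$, and its weight zero part is $R$.

\begin{lemma}\label{lem:pullback}
Let $X\to B\leftarrow X'$ be maps of Tate spaces of finite type, and assume that the pullback $P$ is simply connected. Then $P$ is a Tate space of finite type, and $\calO(P)\simeq\calO(X)\otimes_{\calO(B)}\calO(X')$. In each weight, $M(P_+)$ has a finite filtration with layers
\begin{equation*}
M(X_+)\otimes(\Sigma^{-1}M(B))^{\otimes j}\otimes M(X'_+),\qquad j\geq 0.
\end{equation*}
\end{lemma}
\begin{proof}
Since $B$ is simply connected, the classical Eilenberg--Moore theorem applies on stalks. It shows that the partial totalizations of the cobar construction $\Sigma^\infty(X_+\wedge B_+^{\wedge\bullet}\wedge X'_+)$ approximate $\Sigma^\infty P_+$ to arbitrary connectivity. This remains true after motivic localization. By lemma \ref{lem:approx}, $P$ is a Tate space. The $j$th layer has weights $\geq 2j$, so the tower of motives stabilizes in each weight. The formula for $\calO(P)$ follows by dualizing.
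\end{proof}

\subsection{Hurewicz and Whitehead theorems}

\begin{proposition}\label{prop:hurewicz}
Let $F\in\calE$, and suppose that $M(F)$ has weights $\geq w$. Then the Hurewicz map $\map(S^{2v,v},F)\to M(F)_v$ is an equivalence for $0\leq v\leq w$.
\end{proposition}
\begin{proof}
We may assume $w\geq 2$. First we show that $F$ is $w$-effective. Suppose that $F$ is $n$-effective with $2\leq n<w$, and that $s_nF\neq 0$. By theorem \ref{thm:effective}(a), $s_nF$ has a lowest nonzero homotopy sheaf $A$, say in degree $i$. We have $A_{-n-1}=0$. By theorem \ref{thm:effective}(c), $A=\omega^\infty B$. The composite $F\to s_nF\to\Sigma^iA$ is nonzero, because $f_{n+1}F$ has no maps to shifts of $A$. So we obtain a nonzero map $\sigma^\infty F\to\Sigma^iB$. The unit map from the sphere to $H$ has $1$-effective fiber, so $s_n\sigma^\infty F=s_nM(F)=0$. Thus $\sigma^\infty F$ is $(n+1)$-effective. It therefore admits no nonzero map to $\Sigma^iB$, a contradiction.

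Now let $v<w$. We must show that $\pi_{*,v}F=0$. By theorem \ref{thm:effective}(b), $\Omega_{\bbG_m}^vF$ is $1$-effective. We claim that $p$ acts invertibly on $E(k)$ for every $1$-effective $E$. The argument is due to Bachmann \cite{Bac22}. It is enough to treat $E=\Sigma^\infty(\bbG_m\wedge U_+)$. The $q$-power Frobenius is a natural endomorphism of all smooth $k$-schemes, hence of all $S^1$-spectra, and it acts as the identity on sections over $k$. On $E$ it is the smash product of the Frobenius of $U$ with the $q$th power map of $\bbG_m$. The latter is the element $q$ of $GW(k)_{(p)}=R$. So the identity of $E(k)$ is divisible by $p$, which proves the claim.

It remains to see that $\pi_{*,v}F$ vanishes rationally. Since $k$ is not formally real, the rational sphere is $H\bbQ$. By lemma \ref{lem:EM-spaces}(b), the cofiber of $F_\bbQ\to\omega^\infty M(F)_\bbQ$ lies in $\calE$ and is killed by $\sigma^\infty$. It is therefore zero by theorem \ref{thm:effective}(c). Hence $\map(S^{2v,v},F)_\bbQ=(M(F)_v)_\bbQ=0$.

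Finally let $v=w$, and put $N=M(F)_w\otimes\Sigma^{2w,w}H$. By lemma \ref{lem:EM-spaces}(b), the cofiber of $F\to\omega^\infty N$ lies in $\calE$ and its motive has weights $>w$. The case already proved applies to it.
\end{proof}

Let $X$ be a simply connected space. Replace it by a sectionwise simply connected presheaf, form the Goodwillie tower of the identity \cite{Goodwillie} sectionwise, and apply motivic localization. We obtain a natural tower $X\to P_nX$ with $P_0X=*$ and fiber sequences
\begin{equation}\label{eq:goodwillie}
P_nX\to P_{n-1}X\to\Omega^\infty\Sigma\, \mathbb{D}_nX,\qquad \mathbb{D}_nX=(\partial_n\wedge\Sigma^\infty X^{\wedge n})_{h\Sigma_n}.
\end{equation}
Here $\partial_n$ is a finite spectrum and $\mathbb{D}_1X=\Sigma^\infty X$. The spectrum $\mathbb{D}_nX$ is $(n+1)$-connective, and the connectivity of $X\to P_nX$ tends to infinity. Hence $X=\lim P_nX$. If $X$ is a Tate space, then $\mathbb{D}_nX\in\calE$.

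\begin{proposition}\label{prop:whitehead}
Let $X\to Z$ be a map of Tate spaces, and suppose that the cofiber $N$ of $M(X)\to M(Z)$ has weights $\geq w$.
\begin{enumerate}[(a)]
\item If $\Sigma^\infty Y$ lies in the thick subcategory generated by the spheres $S^{2v,v}$ with $0\leq v<w$, then $\Map(Y,X)\to\Map(Y,Z)$ is an equivalence.
\item If $w\geq 2$, the relative Hurewicz map $\pi_{2w,w}(Z,X)\to\pi_0N_w$ is bijective.
\end{enumerate}
\end{proposition}
\begin{proof}
The cofiber of $\mathbb{D}_nX\to \mathbb{D}_nZ$ lies in $\calE$, and its motive has weights $\geq w+2(n-1)$. By proposition \ref{prop:hurewicz}, it receives no maps from shifts of $\Sigma^\infty Y$. Part (a) follows from \eqref{eq:goodwillie} by induction and passage to the limit.

For $n\geq 2$ the same cofiber receives no maps from shifts of $S^{w,w}$. Hence $\pi_{2w,w}(Z,X)=\pi_{2w,w}(P_1Z,P_1X)$. Now apply proposition \ref{prop:hurewicz} to the cofiber of $\Sigma^\infty X\to\Sigma^\infty Z$.
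\end{proof}

\section{Wilson spaces}

By a \emph{free module} we mean a free graded $L$-module $N$ with finitely many generators in each weight, all in weights $\geq 2$. By theorem \ref{thm:BH}(a), $N$ is the homotopy of a sum $\mathbf N$ of $\MGL$-modules $\Sigma^{2j,j}\MGL$. Mapping spaces between such sums are discrete, so $\mathbf N$ is functorial in $N$. The \emph{Wilson space} of $N$ is $W(N)=\Omega^\infty\mathbf N$. An element $a\in N_j$ determines a map
\begin{equation}\label{eq:monomial}
a\,x_1\cdots x_j\colon(\bbP^\infty)^j\to W(N).
\end{equation}

\begin{lemma}\label{lem:lower}
The space $W(N)$ is a Tate space of finite type, and its motive is Chow connective. The ring $h(W(N)_+)$ is generated by the images of the maps \eqref{eq:monomial}.
\end{lemma}
\begin{proof}
Put $W_j=\Omega^\infty(\mathbf N/f_{j+1}\mathbf N)$, so that $W_1=*$. There are fiber sequences $W_j\to W_{j-1}\to BK$, where $K=\Omega^\infty s_j\mathbf N$ is a finite product of copies of $K_j$. By lemma \ref{lem:EM-spaces}(a), $\Sigma^{-1}M(BK)$ is Chow connective. By lemma \ref{lem:pullback} and induction, $W_j$ is a Tate space of finite type with Chow connective motive.

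The space $W_{j-1}$ is the homotopy quotient of $W_j$ by $K$. All motives involved are Chow connective, so
\begin{equation*}
h(W_{j-1,+})=h(W_{j,+})\otimes_{h(K_+)}R.
\end{equation*}
Thus $h(W_{j,+})$ is generated by the image of $h(K_+)$ together with any lifts of generators of $h(W_{j-1,+})$. By theorem \ref{thm:BH}(b) and induction, it is generated by the images of the maps \eqref{eq:monomial}.

The connectivity of $W(N)\to W_j$ tends to infinity by theorem \ref{thm:BH}(a). The claims pass to $W(N)$ by lemma \ref{lem:approx}.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $V=\Omega^\infty(\MGL\wedge\bbP^n_+)$, where $\MGL$ is not localized at $p$. Every map from a compact $H$-module to $M(V_+)$ factors through $M(U_+)$ for some smooth $k$-scheme $U$.
\end{lemma}
\begin{proof}
Let $\calM$ be the stack of finite syntomic schemes equipped with a map to $\bbP^n$. It is a commutative monoid under disjoint union. By \cite[\S3.4]{EHKSY}, $V$ is the motivic localization of its group completion.

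Let $x\in\calM(k)$ be a rational point of $\bbP^n$. We claim that the motivic localization of $\calM[x^{-1}]$ is already grouplike. It suffices to show that its degree zero part is connected, and by Morel's criterion this can be checked on fields \cite{Morel}. Let $Z\to\bbP^n$ be a point of $\calM$ of degree $d$ over a field. Since $Z$ is Artinian, elementary matrices act transitively on $\bbP^n(Z)$. So the map is connected to the constant map at $x$ by a chain of $\bbA^1$-homotopies. This reduces us to the case $n=0$, where $Z$ becomes homotopic to $dx$ after adding copies of $x$, by \cite[Theorem 1.1]{BEHKSY}.

It follows that $M(V_+)$ is the mapping telescope of multiplication by $x$ on $M(\calM_+)$. The degree $d$ part of $\calM$ is a quotient stack $[U_d/\mathrm{GL}_d]$. Here $U_d$ parametrizes syntomic algebra structures on $\calO^d$ together with a map to $\bbP^n$. It is a smooth scheme, because finite local complete intersections have unobstructed deformations and $\bbP^n$ is smooth. As $\mathrm{GL}_d$ is special, the motive of $[U_d/\mathrm{GL}_d]$ is the sequential colimit of the motives of the smooth schemes $(U_d\times \mathrm{St}_i)/\mathrm{GL}_d$, where the $\mathrm{St}_i$ are Stiefel varieties. The claim follows by compactness.
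\end{proof}

\begin{theorem}\label{thm:wilson}
The motive of $W(N)$ is pure.
\end{theorem}
\begin{proof}
By the K\"unneth formula and a colimit, we may assume that $N$ has one generator, of weight $n$. By the projective bundle formula, $M(W(N))$ is then a retract of the motive $M(V_+)$ of lemma \ref{lem:upper}.

By lemma \ref{lem:lower}, $M(W(N))/p$ is a sum of modules $\Sigma^{a,b}H\bbF_p$ with $a\geq 2b$. Each summand is a compact retract of $M(V_+)/p$, so it is a retract of $M(U_+)/p$ for some smooth $U$. But $H^{a,b}(U;\bbF_p)=0$ for $a>2b$. Hence $a=2b$ for every summand.

Each $M(W(N))_w$ is thus a connective complex with finitely generated homotopy groups whose reduction mod $p$ lies in degree zero. Such a complex is a free $R$-module in degree zero.
\end{proof}

\section{Unstable coalgebras}

A space $Y$ has \emph{pure homology} if $M(Y)$ is pure, of finite type and has weights $\geq 1$. A \emph{pure space} is a Tate space with pure homology. Wilson spaces are pure by theorem \ref{thm:wilson}.

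Suppose that $Y$ has pure homology. By the slice spectral sequence, a basis of $h(Y)$ lifts to $\MGL$-homology. The resulting map from a sum of modules $\Sigma^{2j,j}\MGL$ to $\MGL\wedge Y$ is a map of connective modules that becomes an equivalence after applying $H\wedge_{\MGL}-$. So it is an equivalence. Put
\begin{equation*}
C(Y)=h(Y_+)\otimes\bbQ,\qquad \Lambda(Y)=\pi_{2*,*}(\MGL\wedge Y).
\end{equation*}
It follows that there is an equivalence with a discrete set
\begin{equation}\label{eq:discrete}
\Map(Y,W(N))\simeq\Hom_L(\Lambda(Y),N).
\end{equation}

The graded $\bbQ$-coalgebra $C(Y)$ is connected and cocommutative. We write $\overline C$ for the positive part of such a coalgebra. The rational sphere is $H\bbQ$ and $\MGL_\bbQ=L\otimes H\bbQ$, so $\Lambda(Y)$ is a lattice in $L\otimes\overline{C}(Y)$. Here a \emph{lattice} is a free graded $L$-submodule that spans rationally. We write $A(Y)$ for the pair $(C(Y),\Lambda(Y))$. A map of such pairs is a map of coalgebras that preserves the lattices.

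The same construction with $\MU_{(p)}$ applies to connected topological spaces with free even homology of finite type, where weight is half the degree. For example, $(\bbP^\infty)^j$ and $(\mathbb{CP}^\infty)^j$ have the same pair, because both lattices are determined by the universal formal group law. We write $W^{\mathrm{top}}(N)$ for the infinite loop space of the free $\MU_{(p)}$-module with homotopy $N$.

Let $S(N)$ be the symmetric algebra over $\bbQ$ on $N\otimes\bbQ$. As a coalgebra it is cofree. So an $L$-linear map $\phi\colon L\otimes\overline C\to N\otimes\bbQ$ determines a coalgebra map $\tilde\phi\colon C\to S(N)$ that lifts the restriction of $\phi$ to $\overline C$. The counit $\Sigma^\infty W(N)\to\mathbf N$ induces in this way a map of Hopf algebras $C(W(N))\to S(N)$. It is an isomorphism, because $W(N)$ is rationally a product of Eilenberg--Mac Lane spaces. If a map $Y\to W(N)$ corresponds to $\phi$ under \eqref{eq:discrete}, then it induces $\tilde\phi$ on $C(-)$.

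All of this also holds in topology. We define the lattice
\begin{equation*}
G(N)=\Lambda(W^{\mathrm{top}}(N))\subset L\otimes\overline S(N).
\end{equation*}

\begin{proposition}\label{prop:lattice}
We have $\Lambda(W(N))=G(N)$.
\end{proposition}
\begin{proof}
By lemma \ref{lem:lower} and the graded Nakayama lemma, $L\oplus\Lambda(W(N))$ is the $L$-subalgebra of $L\otimes S(N)$ generated by the images of $\Lambda((\bbP^\infty)^j)$ under the maps \eqref{eq:monomial}. Ravenel and Wilson \cite{RW} proved the same description of $L\oplus G(N)$. The images agree in the two theories, since both are calculated by the formula $\phi\mapsto\tilde\phi$.
\end{proof}

\begin{definition}\label{def:coalgebra}
An \emph{unstable coalgebra} is a pair $A=(C,\Lambda)$ of the following kind. The coalgebra $C$ is a connected cocommutative graded $\bbQ$-coalgebra of finite type with $C_1=0$. The module $\Lambda\subset L\otimes\overline C$ is a lattice. We require that the map $\widetilde{\mathrm{id}}\colon C\to S(\Lambda)$ carry $\Lambda$ into $G(\Lambda)$. We call $A$ \emph{finite-dimensional} if $C$ is.
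\end{definition}

These are the evenly graded unstable coalgebras of \cite{BCM}, described through their rationalizations. The pair $A(X)$ of a pure space is an unstable coalgebra, by proposition \ref{prop:lattice} and the unit map $X\to W(\Lambda(X))$.

Put $\sfW(N)=(S(N),G(N))$. The functor $\sfW$ is right adjoint to the forgetful functor $(C,\Lambda)\mapsto\Lambda$ from unstable coalgebras to free modules, with adjunction $\phi\mapsto\tilde\phi$. Thus $G$ is a comonad on free modules, and we write $\epsilon$ for its counit. Every unstable coalgebra has a cobar resolution
\begin{equation*}
A\to\sfW(G^\bullet\Lambda).
\end{equation*}
On lattices this is $\Lambda\to G^{\bullet+1}\Lambda$, which is split by $\epsilon$ as an augmented cosimplicial $L$-module.

Let $\calC_w(A)$ be the normalized cochain complex of the cosimplicial abelian group
\begin{equation*}
(G^\bullet\Lambda)_w=\Hom\bigl(A(S^{2w}),\sfW(G^\bullet\Lambda)\bigr),
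\end{equation*}
and put $\Ext^{f,w}(A)=H^f\calC_w(A)$. If $A$ comes from a topological space $Y$, then by the definition of the unstable Adams--Novikov spectral sequence
\begin{equation}\label{eq:E2}
\Ext^{f,w}(A)=E_2^{f,2w}(Y).
\end{equation}
We use $\MU_{(p)}$ where \cite{BCM} uses $BP$; this does not change the $E_2$ term.

By \eqref{eq:discrete} and proposition \ref{prop:lattice}, if $Y$ has pure homology then
\begin{equation}\label{eq:adjunction}
\Map(Y,W(N))\simeq\Hom(A(Y),\sfW(N)).
\end{equation}
In particular, the Wilson spaces span an ordinary category, and $A(-)$ identifies it with the category of the coalgebras $\sfW(N)$.

\section{The unstable Adams--Novikov resolution}

Fix an unstable coalgebra $A=(C,\Lambda)$. By \eqref{eq:adjunction}, its cobar resolution lifts uniquely to a cosimplicial space $Z^\bullet$ with $Z^m=W(G^m\Lambda)$. If $A=A(X)$, the coaugmentation lifts uniquely to a map $X\to Z^\bullet$, naturally in $X$.

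All codegeneracies of $Z^\bullet$, and all cofaces other than $d^0$, are induced by $L$-linear maps. As for any grouplike cosimplicial object \cite[X.4.9]{BK}, the map from $G^m\Lambda$ to its matching module is therefore a split surjection. Let $N^m$ be its kernel, the intersection of the kernels of the codegeneracies.

\begin{lemma}\label{lem:vanishing}
The module $N^m$ has weights $\geq m+2$. Hence $\calC_w(A)$ is zero in degrees $>w-2$.
\end{lemma}
\begin{proof}
The module is free, so we may work rationally. The codegeneracies are obtained by applying $\epsilon$ to one of the $m$ copies of $G$, and they form an $m$-dimensional cube. We show by induction on $m$ that this cube has the form
\begin{equation*}
I\longmapsto L\otimes\bigoplus_{J\subset I}V_J,\qquad I\subset\{1,\dots,m\},
\end{equation*}
where the maps are the projections and $V_J$ has weights $\geq |J|+2$. This is clear for $m=0$.

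The next cube is obtained by applying $G=L\otimes\overline S(-)$ and adding the direction $\epsilon$. Choose homogeneous bases $v$ of the $V_J$ and $b$ of $L$. Then $L\otimes\overline S(L\otimes\bigoplus V_J)$ has an $L$-basis consisting of
\begin{enumerate}[(i)]
\item the elements $1\otimes(1\otimes v)$;
\item the elements $1\otimes(b\otimes v)-b\otimes(1\otimes v)$ with $b$ of positive weight;
\item the monomials $1\otimes(b_1\otimes v_1)\cdots(b_r\otimes v_r)$ with $r\geq 2$.
\end{enumerate}
If $v\in V_J$, give (i) the type $J$ and give (ii) the type $J\cup\{m+1\}$. If $v_i\in V_{J_i}$, give (iii) the type $J_1\cup\dots\cup J_r\cup\{m+1\}$. Each map in the new cube kills exactly the basis elements whose type contains its direction, and it preserves the others. The weights in the three cases are at least $|J|+2$, $|J|+3$ and $4+\sum|J_i|$. This completes the induction. The module $N^m\otimes\bbQ$ is $L\otimes V_{\{1,\dots,m\}}$.
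\end{proof}

The next result is a version of Bousfield's theorem on the homology of a cosimplicial space \cite{Bousfield}. The weight grading makes convergence easy.

\begin{proposition}\label{prop:convergence}
The space $\Tot_mZ^\bullet$ is a Tate space of finite type. In weights $\leq m+2$ its motive is pure, and its homology maps isomorphically onto the submodule $R\otimes_L\Lambda$ of $h(Z^0)=R\otimes_LG\Lambda$.
\end{proposition}
\begin{proof}
Let $Q^m$ be the matching space of $Z^\bullet$, and put $F=W(N^m)$. All matching maps of modules split. So $Q^m$ is built by iterated pullbacks along product projections, it is the Wilson space of the matching module, and $Z^m\simeq Q^m\times F$ over $Q^m$. By the K\"unneth formula, $\calO(Q^m)$ is the latching object of the simplicial commutative algebra $\calO(Z^\bullet)$. For $m\geq 1$ we have
\begin{equation}\label{eq:tot}
\Tot_mZ^\bullet=\Tot_{m-1}Z^\bullet\times_{Q^m\times F^{\partial\Delta^m}}(Q^m\times F),
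\end{equation}
where the exponent denotes an unpointed mapping space.

By lemma \ref{lem:vanishing}, $F$ is $(m+1)$-connected. Hence $F^{S^i}$ is simply connected for $i\leq m$, and by induction so is $\Tot_mZ^\bullet$. Lemma \ref{lem:pullback} applies to the pullbacks $F^{S^i}=F\times_{F^{S^{i-1}}}F$. It shows that $F^{S^i}$ is a Tate space of finite type, and that $\calO(F^{S^i})$ is the tensor $S^i\otimes\calO(F)$ in commutative algebras.

Lemma \ref{lem:pullback} now applies to \eqref{eq:tot}. It shows that $\Tot_mZ^\bullet$ is a Tate space of finite type, and that $\calO(\Tot_mZ^\bullet)$ is obtained from $\calO(\Tot_{m-1}Z^\bullet)$ by a pushout along
\begin{equation}\label{eq:attach}
\calO(Q^m)\otimes\bigl(\partial\Delta^m\otimes\calO(F)\bigr)\to\calO(Q^m)\otimes\calO(F).
\end{equation}
This is the pushout that attaches the $m$-skeleton of the geometric realization of $\calO(Z^\bullet)$ in commutative algebras. By induction,
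\begin{equation*}
\calO(\Tot_mZ^\bullet)\simeq\sk_m|\calO(Z^\bullet)|.
\end{equation*}

Since $M(F)$ has weights $\geq m+2$, the map \eqref{eq:attach} is an equivalence in weights $>-(m+2)$. Hence $\sk_m|\calO(Z^\bullet)|\to|\calO(Z^\bullet)|$ is an equivalence in weights $\geq-(m+2)$. Geometric realizations of commutative algebras are calculated on underlying modules. The motives $M(Z^j)$ are pure, and $h(Z^\bullet)=R\otimes_LG^{\bullet+1}\Lambda$ is a split resolution of $R\otimes_L\Lambda$. So $|\calO(Z^\bullet)|$ is the dual of the pure module on $R\oplus(R\otimes_L\Lambda)$. Dualizing gives the claim.
\end{proof}

We regard a cochain complex as a spectrum by placing cohomological degree $f$ in homotopical degree $-f$.

\begin{theorem}\label{thm:maps}
Let $X$ be a pure space.
\begin{enumerate}[(a)]
\item For $w\geq 0$ there is an equivalence $\Map(S^{w,w},X)\simeq\Omega^\infty\Sigma^w\calC_w(A(X))$, natural in $X$. In particular,
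\begin{equation*}
\pi_{s,w}X\cong\Ext^{2w-s,w}(A(X)).
\end{equation*}
\item Let $Y$ be a space with pure homology, and suppose that $\Sigma^\infty Y$ lies in the thick subcategory generated by the spheres $S^{2v,v}$, $v\geq 0$. Then $\Map(Y,X)$ is the discrete set $\Hom(A(Y),A(X))$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $Z^\bullet$ be the resolution of $A(X)$. By proposition \ref{prop:convergence}, the map $X\to\Tot_mZ^\bullet$ is an equivalence on motives in weights $\leq m+2$. By proposition \ref{prop:whitehead}(a), for large $m$ we have
\begin{equation*}
\Map(Y,X)\simeq\Tot_m\Map(Y,Z^\bullet),
\end{equation*}
both for $Y=S^{w,w}$ and for $Y$ as in (b).

Since $\pi_{**}\MGL=L$, the space $\Map(S^{w,w},Z^j)$ is the Eilenberg--Mac Lane space $K((G^j\Lambda)_w,w)$. It is contractible for $w\leq 1$. For $w\geq 2$, the cosimplicial space $\Map(S^{w,w},Z^\bullet)$ is therefore determined by the cosimplicial group $(G^\bullet\Lambda)_w$. Lemma \ref{lem:vanishing} shows that its $m$th partial totalization is $\Omega^\infty\Sigma^w\calC_w(A(X))$ for $m\geq w$. This proves (a).

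In (b), formula \eqref{eq:adjunction} identifies $\Map(Y,Z^\bullet)$ with the cosimplicial set $\Hom(A(Y),\sfW(G^\bullet\Lambda))$. Its totalization is the equalizer of the first two cofaces. This equalizer is $\Hom(A(Y),A(X))$, because the cobar resolution is split on lattices.
\end{proof}

The finite complexes of theorem \ref{thm:equivalence} are pure spaces. Indeed, they are simply connected, and their attaching maps are null on motives because $H_{2w-1,w}$ vanishes on pure modules. They also satisfy the hypothesis on $Y$ in theorem \ref{thm:maps}(b).

\begin{proposition}\label{prop:realization}
Every finite-dimensional unstable coalgebra $A$ is isomorphic to $A(X)$ for such a finite complex $X$.
\end{proposition}
\begin{proof}
Let $d\geq 1$ be a bound for the weights of $C$, and put $Z=\Tot_dZ^\bullet$. For $1\leq w\leq d$ we construct a finite complex $X_w$ with cells of weight $\leq w$, and a map $X_w\to Z$ that is an equivalence on motives in weights $\leq w$. Take $X_1=*$.

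Suppose that $X_{w-1}$ is given. The cofiber of $M(X_{w-1})\to M(Z)$ has weights $\geq w$. By proposition \ref{prop:convergence}, its weight $w$ part is a finitely generated free module in Chow degree zero. By proposition \ref{prop:whitehead}(b), a basis lifts to $\pi_{2w,w}(Z,X_{w-1})$. Attaching the corresponding cells gives $X_w$.

The map $X_d\to Z^0$ equalizes the two cofaces, so it induces a map $A(X_d)\to A$. By construction, this map is an isomorphism on $R\otimes_L\Lambda$. It is therefore an isomorphism on lattices, and hence on coalgebras.
\end{proof}

\section{Spheres and vector bundles over finite fields}

\subsection{The spheres $S^{a,b}$ with $a\geq 2b$}

\begin{proposition}\label{prop:even}
For $n\geq 2$ we have $\pi_{s,w}S^{2n,n}\cong E_2^{2w-s,2w}(S^{2n})$. More generally, let $j\geq 0$, and let $\Sigma_\bullet$ be a finite simplicial model of $S^j$. Then $\pi_{s,w}S^{2n+j,n}$ is the homology in degree $s-2w$ of the total complex of the simplicial cochain complex $\calC_w(A(\Sigma_\bullet\wedge S^{2n}))$.
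\end{proposition}
\begin{proof}
The sphere $S^{2n,n}$ is a pure space with the same coalgebra as $S^{2n}$. The first claim follows from theorem \ref{thm:maps}(a) and \eqref{eq:E2}.

The sphere $S^{2n+j,n}$ is the realization of the simplicial pure space $X_\bullet=\Sigma_\bullet\wedge S^{2n,n}$. All its terms are simply connected. So the spectral sequence for the homotopy groups of a realization applies on stalks, and it is a spectral sequence of strictly $\bbA^1$-invariant sheaves. It follows that the Nisnevich local realization is already $\bbA^1$-local. Since $A\mapsto A_{-w}(k)$ is exact, it also follows that
\begin{equation*}
|\Map(S^{w,w},X_\bullet)|\simeq\Map(S^{w,w},|X_\bullet|).
\end{equation*}
Now use the naturality in theorem \ref{thm:maps}(a). The spectra $\Sigma^w\calC_w$ are connected by lemma \ref{lem:vanishing}, so $\Omega^\infty$ commutes with their realization.
\end{proof}

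\subsection{Punctured affine spaces}

The space $\BSL_r$ is simply connected, and $\BSL_1=*$. The cofiber of $\BSL_{r-1}\to\BSL_r$ is the Thom space of the universal bundle, which is $r$-effective. The usual calculation with Chern classes shows that $M(\BSL_r)$ is pure, with cohomology polynomial on $c_2,\dots,c_r$. So $\BSL_r$ is a pure space, and so is $\BSL$. The cobordism ring of $\BSL_r$ is $L[[c_1,\dots,c_r]]/(c_1(\det))$, as in topology. Hence $A(\BSL_r)=A(\BSU(r))$, compatibly with the maps that increase $r$.

\begin{proposition}\label{prop:odd}
For $n\geq 2$, the $p$-localization of $\Map(S^{w,w},\bbA^n\setminus 0)$ is $\Omega^\infty\Sigma^{w-1}$ of the unstable cobar complex of $S^{2n-1}$ in internal degree $2w-1$. In particular,
\begin{equation*}
\pi_{s,w}(\bbA^n\setminus 0)_{(p)}\cong E_2^{2w-s-1,2w-1}(S^{2n-1}).
\end{equation*}
\end{proposition}
\begin{proof}
There is a fiber sequence $\bbA^n\setminus 0\to\BSL_{n-1}\to\BSL_n$. By theorem \ref{thm:maps}(a), the mapping space in question is $\Omega^\infty\Sigma^{w-1}$ of the cone of
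\begin{equation*}
\calC_w(A(\BSU(n-1)))\to\calC_w(A(\BSU(n))).
\end{equation*}
It remains to identify this cone, which is a question in topology.

For a free module $N$ on generators of either parity, let $U(N)$ be the module of primitives in the $\MU$-homology of its infinite loop space. This is an additive comonad. By \cite[\S\S6--7]{BCM}, if the homology of $Y$ is a cofree coalgebra, then the cobar complex of $Y$ is naturally quasi-isomorphic to the $U$-cobar complex of the primitives $P\MU_*Y$. This applies to $\BSU(r)$ and to $S^{2n-1}$.

The map $P\MU_*\BSU(n-1)\to P\MU_*\BSU(n)$ is a split injection of modules. Its cokernel is free on one class of degree $2n$. So the cone is the $U$-cobar complex of that free module. For $N$ generated in odd degrees, the homology suspension is an isomorphism $\Sigma U(N)\cong U(\Sigma N)$ compatible with the comonad structure \cite{Wilson,BCM}. This identifies the cone with the cobar complex of $S^{2n-1}$, shifted by one in internal degree.
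\end{proof}

\subsection{Vector bundles}

\begin{proof}[Proof of corollary \ref{cor:bundles}]
By homotopy invariance we may assume that $Y$ is projective. Vector bundles on affine spaces are trivial. So homotopy purity gives $Y_+$ a finite filtration whose quotients are spheres $S^{2v,v}$, exactly one of which has $v=0$. Pointed at a rational point, $Y$ therefore satisfies the hypotheses of theorem \ref{thm:maps}(b). The targets are simply connected, so pointed and unpointed homotopy classes agree.

The map in question is thus
\begin{equation*}
\Hom(A(Y),A(\BSL_r))\to\Hom(A(Y),A(\BSL)).
\end{equation*}
It is injective, because $C(\BSL_r)$ is a subcoalgebra of $C(\BSL)$. The lattice $\Lambda(\BSL_r)$ is a direct summand of $\Lambda(\BSL)$, so it is the intersection of $\Lambda(\BSL)$ with $L\otimes\overline C(\BSL_r)$. Hence a map $A(Y)\to A(\BSL)$ factors through $A(\BSL_r)$ if and only if the underlying coalgebra map does. Dually, this says that the rational Chern classes $c_i$ vanish for $i>r$. Finally, the Chow groups of $Y$ are torsion free.
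\end{proof}

\section{Homotopy sheaves at odd primes}

In this section $p$ is odd. The Witt ring of a field of characteristic $p$ is killed by $4$. So after localization at $p$, the element $\eta$ vanishes and Milnor--Witt $K$-theory agrees with Milnor $K$-theory.

\begin{lemma}\label{lem:odd-approx}
If $F\in\calE$ is $c$-connective, then the fiber $F'$ of $F\to\omega^\infty M(F)$ lies in $\calE$ and is $(c+1)$-connective.
\end{lemma}
\begin{proof}
We have $F'\in\calE$ by lemma \ref{lem:EM-spaces}(b). By the triangle identity, $\Sigma M(F')\simeq\Phi(M(F))$. The module $M(F)$ is a colimit of modules $\Sigma^{c+j,j}H$ with $j\geq 2$. So $M(F')$ is $(c+1)$-connective by lemma \ref{lem:EM-spaces}(c).

Suppose that the lowest nonzero homotopy sheaf of $F'$ is in degree $i$. By theorem \ref{thm:effective}(c), $\sigma^\infty F'$ has nonzero homotopy in degree $i$. The sphere and $H$ have the same zeroth homotopy module, so $M(F')$ has nonzero homotopy in degree $i$ as well. Hence $i\geq c+1$.
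\end{proof}

For $w\geq 1$, Morel's sheaf $\mathbf K^{MW}_w$ is the free strictly $\bbA^1$-invariant sheaf on $\bbG_m^{\wedge w}$. So for a strictly $\bbA^1$-invariant sheaf $A$ of $R$-modules we have $A_{-w}(k)=\Hom(\KM_w,A)$. This also holds for $w=0$. Evaluation gives a natural map
\begin{equation}\label{eq:evaluation}
\bigoplus_{w\geq 0}A_{-w}(k)\otimes\KM_w\to A.
\end{equation}
The sheaves $\KM_w$ have no $p$-torsion, by Izhboldin's theorem (see \cite{GL}). So the source of \eqref{eq:evaluation} is an exact functor of $A$.

\begin{proposition}\label{prop:sheaves}
Let $X$ be a Tate space or $\bbA^2\setminus 0$. For $i\geq 3$, evaluation gives an isomorphism
\begin{equation*}
\bigoplus_w\pi_{i+w,w}(X;\bbZ/p^r)\otimes\KM_w\cong\upi_i(X;\bbZ/p^r).
\end{equation*}
\end{proposition}
\begin{proof}
We first show that \eqref{eq:evaluation} is an isomorphism for the sheaves $\upi_i(F/p^r)$ with $F\in\calE$. Suppose that $F=\omega^\infty\Sigma^{a,j}H$. By Geisser and Levine \cite{GL}, the only nonzero homotopy sheaf of $F/p^r$ is $\KM_j/p^r$. The group $(\KM_j/p^r)_{-w}(k)$ is $\bbZ/p^r$ for $w=j$ and zero otherwise, so the claim holds in this case. It then holds for $\omega^\infty N$ for every bounded below Tate module $N$ with weights $\geq 2$. By lemma \ref{lem:odd-approx}, every $F\in\calE$ is approximated to arbitrary connectivity by finite extensions of such spectra. The five lemma gives the claim for $F$.

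For a Tate space $X$, apply the five lemma to the fiber sequences \eqref{eq:goodwillie}, whose layers lie in $\calE$. The case of $\bbA^2\setminus 0=\Omega\BSL_2$ follows from that of $\BSL_2$.
\end{proof}

The spheres $S^{a,b}$ with $b\geq 2$ and $a-b\geq 2$ are Tate spaces. These include $\bbA^n\setminus 0$ for $n\geq 3$. Proposition \ref{prop:odd} identifies $\pi_{i+w,w}(\bbA^n\setminus 0;\bbZ/p^r)$ with $E_2^{w-i-1,2w-1}(S^{2n-1};\bbZ/p^r)$, and theorem \ref{thm:sheaves} follows. In the same way, every pure space $X$ satisfies
\begin{equation*}
\upi_i(X;\bbZ/p^r)\cong\bigoplus_wH^{w-i}\bigl(\calC_w(A(X))/p^r\bigr)\otimes\KM_w,\qquad i\geq 3.
\end{equation*}

\end{document}
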